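\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathfrak{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\leT}{\leq_{\mathrm{T}}}

\begin{document}

\title{Types in dependent theories have finitely many cofinalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a structure theorem for types over arbitrary sets in dependent (NIP) theories: every $\varphi$-type is a limit of uniformly definable approximations, indexed by a product of boundedly many regular cardinals. No saturation or cardinal arithmetic is assumed. The result rests on a classification of the directed sets which occur in NIP structures: each is Tukey equivalent to a finite product of regular cardinals. It follows that a theory is NIP exactly when its externally definable sets are obtained from definable sets by finitely many rounds of unions of chains. We deduce a criterion of Marker--Steinhorn type for all countable NIP theories. We also show that the image of a Boolean type with values in a complete $\kappa$-c.c.\ algebra needs fewer than $\kappa$ generators, unless the algebra contains a $\kappa$-Suslin tree.
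\end{abstract}

\maketitle

\section{Introduction}

A $\varphi(x,y)$-type $p$ over a set $A$ of $y$-tuples is described by the set
\[
X_p=\{a\in A\mid \varphi(x,a)\in p\}.
\]
In a stable theory this set is definable. Shelah's thesis on dependent theories is that their types combine what happens in stable theories with what happens in linear orders. He established forms of this for sufficiently saturated models \cite{Sh900,Sh950}, and left general models for a later stage \cite[Thesis 0.1]{Sh950}. In this paper we give a form of the thesis which holds over every set.

Let us see what can be expected. In a dense linear order, the lower half of a cut is the union of a chain of intervals, and the length of this chain can be any regular cardinal. Now take two irrational cuts whose lower halves $X_1,X_2$ have cofinalities $\omega$ and $\omega_1$. A definable subset of $X_1\times X_2$ is bounded in each $X_i$, so $X_1\times X_2$ is not the union of a chain of definable sets. It is, however, the union of a family of rectangles indexed by $\omega\times\omega_1$. In the random graph there is no such description, since an externally definable set can be as large as we like and have only finite definable subsets.

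Our main result says that under NIP nothing worse than the rectangle happens. Call a product $\kappa_1\times\dots\times\kappa_l$ of infinite regular cardinals $\kappa_1<\dots<\kappa_l$, ordered coordinatewise, a \emph{box}. We allow $l=0$.

\begin{thm}\label{thm:intro-types}
Assume that $T$ is NIP. For every $\varphi(x,y)$ there are a formula $\theta(y,z)$ and $n<\omega$ with the following property. For every set $A$ of at least two $y$-tuples and every $p\in S_\varphi(A)$, there are a box $\Lambda$ with at most $n$ factors and tuples $\langle d_\alpha\mid\alpha\in\Lambda\rangle$ from $A$ such that for all $a\in A$:
\begin{enumerate}
\item if $\varphi(x,a)\in p$, then $\theta(a,d_\alpha)$ holds for all large enough $\alpha\in\Lambda$;
\item if $\neg\varphi(x,a)\in p$, then $\theta(a,d_\alpha)$ holds for no $\alpha\in\Lambda$.
\end{enumerate}
Moreover, $X_p$ is obtained from sets of the form $\theta(A,d)$, with $d$ from $A$, by at most $n$ rounds of taking unions of chains.
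\end{thm}

The case $l=0$ is definability of types. The theorem comes from the following statement about orders.

\begin{thm}\label{thm:intro-tukey}
Let $\leq$ be a quasi-order definable in an NIP structure, and let $P$ be any directed subset of its domain. Then $P$ is Tukey equivalent to a unique box. The number of factors is at most the VC-dimension of the family of principal ideals.
\end{thm}

The set $P$ need not be definable. For comparison, under CH there are $2^{\aleph_1}$ Tukey types of directed sets of size $\aleph_1$ \cite{Tod}. Only four of them, namely $1$, $\omega$, $\omega_1$ and $\omega\times\omega_1$, occur in NIP structures.

We give two applications. Marker and Steinhorn \cite{MS} showed that all types over an o-minimal structure are definable as soon as its cuts are. Once cuts are replaced by chains, there is a criterion of this kind for every countable NIP theory.

\begin{thm}\label{thm:intro-MS}
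Let $T$ be countable and NIP, and let $A$ be any set. Then all types over $A$ are definable iff the union of every chain of uniformly $A$-definable sets of tuples from $A$ is $A$-definable, in the sense of traces on $A$.
\end{thm}

The second application concerns the Boolean types of Kaplan, Segel and Shelah \cite{KSS}, that is, homomorphisms from the algebra of formulas to a Boolean algebra $\B$. They proved that for a stable formula such a type is an average of ordinary types. For an NIP formula they proved that the image has size at most $2^{<\kappa}$ when $\B$ is $\kappa$-c.c. We extend the first result to NIP theories (Corollary \ref{cor:averages}), and determine when the size bound comes from a small set of generators.

\begin{thm}\label{thm:intro-suslin}
Let $\kappa$ be regular and uncountable, and let $\B$ be a complete $\kappa$-c.c.\ Boolean algebra. The following are equivalent.
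\begin{enumerate}
\item $\B$ contains no $\kappa$-Suslin tree.
\item Whenever $T$ is NIP, $|T|+|x|<\kappa$ and $p$ is a $\B$-type in $x$ over any set, the complete subalgebra generated by the image of $p$ is completely generated by fewer than $\kappa$ elements.
\item The same holds for $T=DLO$ and a single variable $x$.
\end{enumerate}
\end{thm}

So any obstruction that occurs in some dependent theory already occurs in a linear order.

The closest earlier work is that of Bays, Ben-Neria, Kaplan and Simon \cite{BBKS}. They showed that a cofinal family of finite subsets of $\omega_1$ is never definable in an NIP structure. They deduced that an externally definable set of size $\mu^+$ has a definable subset of size at least $\mu$. These results exclude particular behaviors, and Theorems \ref{thm:intro-types} and \ref{thm:intro-tukey} give the full classification behind them (see Corollary \ref{cor:size}). Our shattering arguments by downward induction follow the pattern of \cite[Proposition 3.3]{BBKS}. Our use of Lemma \ref{lem:decide} is in the spirit of \cite[Section 4]{BBKS} and of the polarized partition theorems of \cite[Section 4A]{Sh950}.

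Uniform approximation of $X_p$ from inside is due to Chernikov and Simon \cite{CS1,CS2}, and we use the stronger form found by Bays, Kaplan and Simon \cite{BKS}. Over countable sets, convergence of sequences in NIP theories was studied in \cite{Sim}. Directed sets definable in o-minimal structures were analyzed in \cite{ATW}. Boxes also appear in the theorem of Milner and Pouzet \cite{MP} on directed sets without infinite antichains, a hypothesis that we do not make. Finally, the decompositions of \cite{Sh900,Sh950} are designed for counting types over saturated models. They are of a different form from ours, and we do not reprove them.

\subsection{Structure of the paper}

Section \ref{sec:directed} deals with directed sets and proves Theorem \ref{thm:intro-tukey}. Section \ref{sec:types} turns to types. We prove Theorem \ref{thm:intro-types} in Subsection \ref{sub:limits} and Theorem \ref{thm:intro-MS} in Subsection \ref{sub:MS}. In Subsection \ref{sub:split} we separate the cofinalities of a type which lie below a given cardinal from the remaining ones. Section \ref{sec:boolean} applies all this to Boolean types and proves Theorem \ref{thm:intro-suslin}.

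We write $T$ for a complete theory and $\C$ for its monster model. Parameter sets are small subsets of $\C$, or small sets of tuples from it.

\section{Directed sets in dependent structures}\label{sec:directed}

\subsection{Basic definitions}

In this subsection we recall Tukey reducibility and fix notation.

A quasi-order is \emph{directed} if it is nonempty and every finite subset has an upper bound. It is \emph{$\kappa$-directed} if every subset of size $<\kappa$ has one. An \emph{ideal} is a directed and downward closed subset. We write $\cf(P)$ for the least size of a cofinal subset of $P$.

\begin{defn}
Let $P,Q$ be directed. A map $f:Q\to P$ \emph{converges} if for every $a\in P$ we have $f(q)\geq a$ for all large enough $q$. We write $P\leT Q$ if there is such a map. We call $P$ and $Q$ \emph{Tukey equivalent} if $P\leT Q\leT P$.
\end{defn}

The relation $\leT$ is transitive, and a directed set is Tukey equivalent to each of its cofinal subsets. If $P\leT Q$ then $\cf(P)\leq\cf(Q)$. Given a convergent $f:Q\to P$, we put
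\begin{equation}\label{eq:pieces}
P_q=\{a\in P\mid a\leq f(q')\text{ for all }q'\geq q\}.
\end{equation}
These sets are downward closed, increase with $q$ and cover $P$. The element $f(q)$ is an upper bound of $P_q$.

\begin{defn}
The \emph{spectrum} $\spec(P)$ is the set of infinite regular $\kappa$ for which $P$ has a sequence $\langle a_\xi\mid\xi<\kappa\rangle$ with no bounded cofinal subsequence.
\end{defn}

\begin{rem}\label{rem:spec}
We have $\kappa\in\spec(P)$ iff $\kappa\leT P$. Indeed, given such a sequence, the map $y\mapsto\sup\{\xi\mid a_\xi\leq y\}$ converges. Conversely, if $g:P\to\kappa$ converges, choose $a_\xi$ such that $g(y)\geq\xi$ for all $y\geq a_\xi$. So the spectrum is invariant under Tukey equivalence.

The spectrum of a box is its set of factors. To see this, let $\kappa$ be regular and not a factor. Any $\kappa$-sequence in the box is bounded in the coordinates above $\kappa$, and has a cofinal subsequence which is constant in the coordinates below $\kappa$.
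\end{rem}

Recall that $M^{\Sh}$ is the expansion of $M$ by all externally definable sets.

\begin{fact}\label{fact:Sh}\cite{Sh783}
If $M$ is NIP, then so is $M^{\Sh}$.
\end{fact}

\begin{rem}\label{rem:ideal}
Every ideal $P$ of a quasi-order definable in $M$ is definable in $M^{\Sh}$. Take an ultrafilter on $P$ containing all the sets $\{y\in P\mid y\geq a\}$, $a\in P$, and let $c$ realize its average type over $M$. Then $P$ is the set of $a$ in $M$ with $a\leq c$.
\end{rem}

\begin{defn}\cite{KSS}
Let $\B$ be a Boolean algebra with $0\neq1$. A \emph{$\B$-type in $x$ over $A$} is a homomorphism to $\B$ from the algebra $L_x(A)$ of $A$-definable sets in $x$.
\end{defn}

\subsection{Three consequences of finite VC-dimension}

Each lemma in this subsection uses NIP for a single formula. The first is about Boolean types.

\begin{lem}\label{lem:decide}
Let $\psi(z,w)$ be NIP and let $p$ be a $\B$-type in $z$ over $A$. There are nonzero $\fb_1,\dots,\fb_m\in\B$ such that for every $a$ from $A$, some $\fb_j$ lies below $p(\psi(z,a))$ or below its complement.
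\end{lem}

\begin{proof}
If $p(\psi(z,a_1)),\dots,p(\psi(z,a_r))$ are independent in $\B$, then the sets $\psi(\C,a_i)$ are independent. So $r$ is bounded. Take such a tuple with $r$ maximal, and let the $\fb_j$ be the $2^r$ atoms of the algebra which it generates. A value $p(\psi(z,a))$ splitting every $\fb_j$ would give a longer independent tuple.
\end{proof}

For the next two lemmas, let $P$ be directed. Assume that the sets $\{a\in P\mid a\leq y\}$, $y\in P$, shatter no set of size $N$, where $N$ is finite.

\begin{lem}\label{lem:few}
$|\spec(P)|<N$.
\end{lem}

\begin{proof}
Suppose that $\kappa_1<\dots<\kappa_N$ are in the spectrum, as witnessed by the sequences $\langle a^j_\xi\mid\xi<\kappa_j\rangle$. For $s\subseteq\{1,\dots,N\}$ and $\alpha\in\prod_j\kappa_j$, choose an upper bound $y_s(\alpha)$ of $\{a^j_{\alpha_j}\mid j\in s\}$ which depends only on $\alpha|_s$. Let
\[
W_j=\{\alpha\mid a^j_{\alpha_j}\leq y_s(\alpha)\text{ for some }s\text{ with }j\notin s\}.
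\]
When the coordinates other than $\alpha_j$ are fixed, only boundedly many values of $\alpha_j$ put $\alpha$ in $W_j$.

Choose $\alpha_N,\dots,\alpha_1$ in this order. At stage $j$ there are fewer than $\kappa_j$ possibilities for $(\alpha_1,\dots,\alpha_{j-1})$, so we can choose $\alpha_j$ such that $\alpha\notin W_j$ for all of them. In the end $a^j_{\alpha_j}\leq y_s(\alpha)$ iff $j\in s$, and we have shattered a set of size $N$.
\end{proof}

A \emph{condition} is a subset of $P$ defined by a conjunction of at most $N$ formulas of the form $a\leq y$ or $a\not\leq y$, with $a\in P$. Let $Q\subseteq P$ be directed. A condition $C$ is \emph{compatible} with $Q$ if every $q\in Q$ lies below an element of $C$. It \emph{absorbs} $a\in P$ over $Q$ if there is $q\in Q$ such that every element of $C$ above $q$ is above $a$.

\begin{lem}\label{lem:absorb}
Let $\lambda$ be an uncountable cardinal. There is a directed $Q\subseteq P$ of size $<\lambda$ such that for every $S\subseteq P$ of size $<\lambda$, some condition compatible with $Q$ absorbs all the elements of $S$ over $Q$.
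\end{lem}

\begin{proof}
Suppose not. Every subset of $P$ of size $<\lambda$ is contained in a directed one of size $<\lambda$. So we can find directed sets $Q_0\subseteq\dots\subseteq Q_N$ such that, for $1\leq j\leq N$, no condition compatible with $Q_{j-1}$ absorbs all of $Q_j$ over $Q_{j-1}$.

We choose $a_j\in Q_j$ for $j=N,\dots,1$. We require that each condition which prescribes the truth values of $a_j\leq y,\dots,a_N\leq y$ is compatible with $Q_{j-1}$.

Suppose that $a_{j+1},\dots,a_N$ were chosen, and let $C$ range over the $2^{N-j}$ conditions which they determine. (For $j=N$ the only one is $P$.) Each $C$ is compatible with $Q_j$, hence with $Q_{j-1}$. So some $a_C\in Q_j$ is not absorbed by $C$ over $Q_{j-1}$. Let $a_j\in Q_j$ be above all the $a_C$.

For each $q\in Q_{j-1}$, some $y\in C$ is above $q$ and not above $a_C$, hence not above $a_j$. Thus $C\wedge a_j\not\leq y$ is compatible with $Q_{j-1}$. So is $C\wedge a_j\leq y$, since $Q_j$ is directed and $C$ is compatible with it.

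At the end, all $2^N$ conditions on $a_1,\dots,a_N$ are nonempty, a contradiction.
\end{proof}

\subsection{The classification}

In this subsection we prove Theorem \ref{thm:intro-tukey}. In Lemma \ref{lem:absorb}, the element $q$ needed to absorb $a$ may depend on the condition. The main step is to remove this dependence. Here we need NIP for a formula with a quantifier.

\begin{prop}\label{prop:step}
Let $P$ be a directed quasi-order definable in an NIP structure $M$, and assume that $\lambda=\cf(P)$ is uncountable. Then $\lambda$ is regular, and $P\leT Q\times\lambda$ for some directed $Q\subseteq P$ of size $<\lambda$.
\end{prop}

\begin{proof}
Let $Q$ be as in Lemma \ref{lem:absorb}. Write a cofinal subset of $P$ as an increasing union of sets $S_\beta$, $\beta<\cf(\lambda)$, each of size $<\lambda$. Let $C_\beta$ be a condition compatible with $Q$ which absorbs all of $S_\beta$ over $Q$. For $q\in Q$ choose $y_{q,\beta}\in C_\beta$ above $q$.

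The elements $y_{q,\beta}$ form a cofinal subset of $P$ of size at most $|Q|\cdot\cf(\lambda)$. Hence $\cf(\lambda)=\lambda$.

There are only finitely many shapes of conditions. Passing to a cofinal subsequence, we may assume that $C_\beta=\chi(P,c_\beta)$ for a single formula $\chi(y,z)$. Let
\[
\psi(z;a,q)\;=\;\forall y\in P\,\bigl(\chi(y,z)\wedge q\leq y\rightarrow a\leq y\bigr).
\]
This formula remains true when $q$ is increased. For each $a\in P$ and all large enough $\beta$, there is $q\in Q$ such that $\psi(c_\beta;a,q)$ holds.

Let $\B$ be the power set of $\lambda$ modulo the bounded sets. Sending a formula $\rho(z)$ to the class of $\{\beta\mid M\models\rho(c_\beta)\}$ defines a $\B$-type over $M$. By Lemma \ref{lem:decide}, there are unbounded sets $E_1,\dots,E_m\subseteq\lambda$ such that for each pair $(a,q)$, the truth value of $\psi(c_\beta;a,q)$ is eventually constant on at least one $E_j$.

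We claim:
\begin{itemize}
\item[$(*)$] For each $a\in P$ there are $q_a\in Q$ and $j\leq m$ such that $\psi(c_\beta;a,q_a)$ holds for all large enough $\beta\in E_j$.
\end{itemize}
Since $\lambda$ is regular and $|Q|<\lambda$, for each $j$ there is $q_j\in Q$ such that $\psi(c_\beta;a,q_j)$ holds for unboundedly many $\beta\in E_j$. Let $q_a\in Q$ be above $q_1,\dots,q_m$. Then $\psi(c_\beta;a,q_a)$ holds unboundedly often on every $E_j$. On one of them its truth value is eventually constant, which proves $(*)$.

For $\xi<\lambda$ let $\beta_j(\xi)=\min(E_j\setminus\xi)$. Let $f(q,\xi)$ be an upper bound in $P$ of
\[
y_{q,\beta_1(\xi)},\ \dots,\ y_{q,\beta_m(\xi)}.
\]
Fix $a$, and take $q_a$ and $j$ from $(*)$. If $q\geq q_a$ and $\xi$ is large enough, then $\psi(c_{\beta_j(\xi)};a,q_a)$ holds. As $y_{q,\beta_j(\xi)}$ belongs to $C_{\beta_j(\xi)}$ and is above $q_a$, it is above $a$. Hence $f(q,\xi)\geq a$, and $f:Q\times\lambda\to P$ converges.
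\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro-tukey}]
Let $M$ be the given structure. We first show, by induction on $\lambda=\cf(P)$, that $P$ is Tukey below a box whose factors are at most $\lambda$.

We may replace $P$ by its downward closure. By Remark \ref{rem:ideal} and Fact \ref{fact:Sh}, it is then definable in the NIP structure $M^{\Sh}$. If $\lambda$ is finite then $P$ has a greatest element, and if $\lambda=\omega$ then $P$ has a cofinal $\omega$-chain. Otherwise, by Proposition \ref{prop:step}, $\lambda$ is regular and $P\leT Q\times\lambda$ with $Q\subseteq P$ directed of size $<\lambda$. By induction $Q\leT\Lambda'$ for a box $\Lambda'$ with factors $<\lambda$. So $P\leT\Lambda'\times\lambda$.

Now take a convergent $f:\Lambda\to P$, where $\Lambda$ is a box with as few factors as possible. We show that every factor $\kappa$ is in $\spec(P)$. Suppose not, and write $\Lambda=\Lambda'\times\kappa$ up to the order of the factors. For each $\alpha\in\Lambda'$, some cofinal subsequence of $\langle f(\alpha,\xi)\mid\xi<\kappa\rangle$ has an upper bound $f'(\alpha)$. In the notation of \eqref{eq:pieces}, $f'(\alpha)$ bounds $\bigcup_{\xi<\kappa}P_{(\alpha,\xi)}$. These unions increase with $\alpha$ and cover $P$, so $f'$ converges. This contradicts minimality.

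By Remark \ref{rem:spec} there is a convergent map from $P$ to each factor of $\Lambda$. Together these give a convergent map from $P$ to $\Lambda$. So $P$ and $\Lambda$ are Tukey equivalent, and the factors of $\Lambda$ are exactly the members of $\spec(P)$. Their number is bounded by Lemma \ref{lem:few}.
\end{proof}

We will also need to pass from boxes to chains.

\begin{lem}\label{lem:chains}
Assume that $P$ is Tukey below a box with $l\geq1$ factors. Then $P$ is the union of a chain of ideals, each Tukey below a box with $l-1$ factors.
\end{lem}

\begin{proof}
Let $f:\Lambda'\times\kappa_l\to P$ converge, where $\Lambda'=\kappa_1\times\dots\times\kappa_{l-1}$.

If $l=1$, every subset of $P$ of size $<\kappa_1$ lies in one of the sets \eqref{eq:pieces} and so is bounded. We can therefore choose an increasing sequence $\langle b_\xi\mid\xi<\kappa_1\rangle$ with $b_\xi\geq f(\xi)$. The principal ideals of the $b_\xi$ are as required.

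Assume $l\geq2$. For $\delta<\kappa_l$ let
\[
J_\delta=\bigcup\{P_{(\alpha,\xi)}\mid\alpha\in\Lambda',\ \xi<\delta\}.
\]
Since $|\Lambda'|<\kappa_l$, for a club of $\delta$ the map $f$ sends $\Lambda'\times\delta$ into $J_\delta$. For such $\delta$, the set $J_\delta$ is an ideal and $f:\Lambda'\times\delta\to J_\delta$ converges. Unboundedly many of these $\delta$ have cofinality $\kappa_1$. For them, $\Lambda'\times\delta$ has a cofinal subset isomorphic to $\Lambda'$.
\end{proof}

\begin{example}
Theorem \ref{thm:intro-tukey} is sharp in three respects.
\begin{enumerate}
\item Every box occurs, since it is interpretable in a disjoint union of linear orders.
\item It is not enough that the formula $x\leq y$ be NIP. By \cite[Theorem 3.8]{BBKS} there is a cofinal family $\mathcal F$ of finite subsets of $\omega_1$ with VC-dimension $2$. Order $\mathcal F$, together with all singletons, by inclusion. Every finite subset of $\omega_1$ is contained in a member of $\mathcal F$, so this order is directed. Its bounded subsets are finite. If it were Tukey below a box, it would be the union of an increasing family of finite sets indexed by that box, hence countable (see the proof of Corollary \ref{cor:size}). On the other hand, the members of $\mathcal F$ can be chosen as in \cite{BBKS} to be the finite sets closed under a binary closure relation, and membership in them is NIP. So NIP for the relation between points and members of the family does not suffice. (It is this relation, and not the full first order theory, that has finite VC-dimension here.)
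\item One cannot ask for a cofinal subset isomorphic to the box. Order $\omega\times\omega_1$ by putting $(n,\xi)<(n',\xi')$ iff $n<n'$ and $\xi<\xi'$. This order is NIP and has spectrum $\{\omega,\omega_1\}$, but all its chains are countable.
\end{enumerate}
\end{example}

\section{Types over arbitrary sets}\label{sec:types}

Unless stated otherwise, in this section $T$ is NIP, $\varphi(x,y)$ is a formula and $A$ is a set of at least two $y$-tuples.

\subsection{Directed definitions}

In this subsection we write $X_p$ as a directed union of uniformly definable sets. Whether honest definitions can be made directed is asked in \cite[Question 6.24]{Che}. The form that we need is a quick consequence of a theorem of Bays, Kaplan and Simon, and the definition below is their honest definition.

A type $q\in S_\varphi(A)$ is \emph{$k$-compressible} if each of its finite subsets is implied by a conjunction of at most $k$ of its members.

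\begin{fact}\label{fact:BKS}\cite[Section 5]{BKS}
If $\varphi$ is NIP, there are $k,m<\omega$ such that for every $A$ and every $p\in S_\varphi(A)$ there are $k$-compressible $q_1,\dots,q_m\in S_\varphi(A)$ for which every member of $p$ belongs to more than half of the $q_i$.
\end{fact}

For a $k$-compressible $q$, let $P(q)$ be the set of nonempty conjunctions of at most $k$ members of $q$. Put $\zeta\leq\zeta'$ if $\zeta'\vdash\zeta$. By $k$-compressibility, $P(q)$ is directed. Since $|A|\geq2$, its elements are equivalent to instances over $A$ of the single formula
\begin{equation}\label{eq:code}
\bigwedge_{j<k}\bigl(\varphi(x,z_j)\leftrightarrow z'_j=z''_j\bigr).
\end{equation}
Thus $P(q)$ can be identified with a directed subset of a definable quasi-order.

\begin{lem}\label{lem:directed}
There is a formula $\theta(y,z)$, depending only on $\varphi$, with the following property. For every $A$ and $p\in S_\varphi(A)$ there is a set $P$ of tuples from $A$ such that $\{\theta(\C,d)\mid d\in P\}$ is directed under inclusion and $X_p=\bigcup_{d\in P}\theta(A,d)$.
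\end{lem}

\begin{proof}
Take $q_1,\dots,q_m$ from Fact \ref{fact:BKS}. For $(\zeta_1,\dots,\zeta_m)\in\prod_iP(q_i)$, consider the set of $b\in\C^y$ such that $\zeta_i\vdash\varphi(x,b)$ for more than half of the indices $i$. By \eqref{eq:code}, these sets are instances over $A$ of one formula $\theta$. They increase with $(\zeta_1,\dots,\zeta_m)$, so they form a directed family.

An element $a\in A$ lies in one of them iff $\varphi(x,a)$ belongs to more than half of the $q_i$, that is, iff $\varphi(x,a)\in p$.
\end{proof}

\subsection{Types as limits}\label{sub:limits}

Given a family of sets, say that its members have \emph{chain rank} $0$. Say that a set has chain rank at most $j+1$ if it is the union of a chain of sets of chain rank at most $j$.

\begin{proof}[Proof of Theorem \ref{thm:intro-types}]
Take $\theta$ from Lemma \ref{lem:directed}. Quasi-order its parameters by putting $d\leq d'$ iff $\theta(\C,d)\subseteq\theta(\C,d')$. Let $n$ be the VC-dimension of the family of principal ideals of this definable quasi-order.

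Given $p$, let $P$ be as in Lemma \ref{lem:directed}. By Theorem \ref{thm:intro-tukey}, there is a convergent map $\alpha\mapsto d_\alpha$ to $P$ from a box with $l\leq n$ factors. It satisfies (1) and (2).

For the last assertion, we show by induction on $j$ that if a directed $J\subseteq P$ is Tukey below a box with $j$ factors, then $\bigcup_{d\in J}\theta(A,d)$ has chain rank at most $j$ over the sets $\theta(A,d)$. If $j=0$ then $J$ has a greatest element. The inductive step is Lemma \ref{lem:chains}.
\end{proof}

\begin{rem}
Applying the theorem to each formula, we see that a complete type in finitely many variables involves at most $|T|$ regular cardinals, and each formula involves boundedly many. If $T$ is stable, a definable quasi-order has no infinite strictly increasing sequence, so every $P$ has a greatest element and the box has no factors.
\end{rem}

The conclusion characterizes dependence.

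\begin{cor}
An arbitrary complete theory $T$ is NIP iff in each of its models, every externally definable set has finite chain rank over the definable sets.
\end{cor}

\begin{proof}
One direction is Theorem \ref{thm:intro-types}. Suppose that $\varphi(x,y)$ has IP. In a Skolemization of $T$, choose an indiscernible sequence $\langle a_\xi\mid\xi<\aleph_\omega\rangle$ and a tuple $c$ such that $\varphi(c,a_\xi)$ holds iff $\xi$ is even. Let $M$ be the Skolem hull of the sequence, and let $X=\varphi(c,M)$.

For a set $D$ definable in $M$, the set of $\xi$ with $a_\xi\in D$ is a finite union of intervals. If $D\subseteq X$, it is therefore finite. The union of a chain of finite sets is countable, and the union of a chain of sets of size at most $\aleph_i$ has size at most $\aleph_{i+1}$. So a subset of $X$ of finite chain rank contains fewer than $\aleph_\omega$ of the $a_\xi$, and is not $X$.
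\end{proof}

The main theorem of \cite{BBKS} can now be read off the box.

\begin{cor}\label{cor:size}\cite{BBKS}
Let $\mu$ be infinite, and let $X$ be externally definable in an NIP structure. If every definable subset of $X$ has size $<\mu$, then $|X|\leq\mu$.
\end{cor}

\begin{proof}
In the notation of Theorem \ref{thm:intro-types}, let $X_\alpha=\bigcap_{\beta\geq\alpha}\theta(M,d_\beta)$. This is an increasing family of sets of size $<\mu$, indexed by a box, with union $X$.

For regular $\kappa\neq\cf(\mu)$, an increasing $\kappa$-sequence of sets of size $<\mu$ has union of size $<\mu$. So we may first take the unions along all the factors different from $\cf(\mu)$, and the sizes stay below $\mu$. At most one factor remains, and it equals $\cf(\mu)$. Hence $|X|\leq\mu$.
\end{proof}

\subsection{A criterion for definability of types}\label{sub:MS}

In this subsection $A$ is a set of elements. Call $X\subseteq A^y$ \emph{definable in $A$} if $X=\theta(A^y,d)$ for some formula $\theta$ and some tuple $d$ from $A$. The second condition in Theorem \ref{thm:intro-MS} reads as follows: for each $\theta$, the union of every chain of sets of the form $\theta(A^y,d)$, with $d$ from $A$, is definable in $A$.

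\begin{proof}[Proof of Theorem \ref{thm:intro-MS}]
The case $|A|\leq1$ is trivial. Suppose that all types over $A$ are definable, and let a chain be given. Realize the average type over $A$ of its parameters, along an ultrafilter containing the final segments of the chain, by a tuple $c$. The union of the chain is $\theta(A^y,c)$. It is definable in $A$ because $\tp(c/A)$ is definable.

Conversely, assume the condition on chains. By Lemma \ref{lem:directed} it is enough to prove the following: if $P$ is a set of tuples from $A$, directed under inclusion of the sets $\theta(\C,d)$, then $\bigcup_{d\in P}\theta(A^y,d)$ is definable in $A$. We use induction on $\lambda=\cf(P)$.

If $\lambda\leq\omega$ then $P$ has a cofinal chain, and the hypothesis applies. Otherwise $\lambda$ is regular, since by Theorem \ref{thm:intro-tukey} it is the largest factor of a box. Write a cofinal subset of $P$ as an increasing union of directed sets $P^\xi$, $\xi<\lambda$, each of size $<\lambda$. By induction, each $X^\xi=\bigcup_{d\in P^\xi}\theta(A^y,d)$ is definable in $A$.

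As $T$ is countable and $\lambda$ is regular and uncountable, unboundedly many $X^\xi$ are defined by instances of one formula. They form a chain, so their union is definable in $A$.
\end{proof}

In a particular theory, such as an o-minimal one, far fewer chains need to be tested. We do not know how far this can be pushed in general.

\begin{question}
When $A$ is a model, is it enough in Theorem \ref{thm:intro-MS} to consider the branches of trees interpretable in $A$?
\end{question}

\subsection{Splitting a type at a cardinal}\label{sub:split}

In this subsection $\kappa$ is regular and uncountable, and \emph{small} means of size $<\kappa$. We show that once the cofinalities below $\kappa$ are held fixed, what remains of a type is definable on every small set.

\begin{prop}\label{prop:split}
Let $q\in S_\varphi(A)$ be $k$-compressible. There are a box $I$ with factors $<\kappa$ and consistent partial types $\pi_i(x)$ over $A$, for $i\in I$, such that:
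\begin{enumerate}
\item each member of $q$ follows from $\pi_i$ for all large enough $i$;
\item each small set of consequences of $\pi_i$ follows from a single formula over $A$, which is itself a consequence of $\pi_i$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $P=P(q)$. By Theorem \ref{thm:intro-tukey} there is a convergent $f:I\times\Lambda'\to P$, where $I$ and $\Lambda'$ are boxes with factors $<\kappa$ and $\geq\kappa$ respectively. Then $I$ is small and $\Lambda'$ is $\kappa$-directed. Let
\[
P^i=\bigcup_{t\in\Lambda'}P_{(i,t)}.
\]
These sets increase with $i$ and cover $P$.

We claim that for each $i$ there is $i'\geq i$ such that every small subset of $P^i$ has an upper bound in $P^{i'}$. Indeed, such a subset lies in $P_{(i,t)}$, and so is bounded by $f(i,t)$, for all large enough $t$. Since $I$ is small and $\Lambda'$ is $\kappa$-directed, there is $i'\geq i$ such that $f(i,t)\in P^{i'}$ for a cofinal set of $t$.

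Choose $N$ such that no $N$ instances of \eqref{eq:code} are independent. Fix $i$. By the claim there are sets
\[
P^i=B_0\subseteq B_1\subseteq\dots\subseteq B_N\subseteq P
\]
such that every small subset of $B_{l-1}$ has an upper bound in $B_l$.

We try to choose $\zeta_l\in B_l$ for $l=N,\dots,1$, such that every conjunction $\pm\zeta_l\wedge\dots\wedge\pm\zeta_N$ is consistent with $B_{l-1}$. By the choice of $N$, we get stuck at some $l\geq1$. Let $\mathcal C$ be the finite set of conjunctions $\pm\zeta_{l+1}\wedge\dots\wedge\pm\zeta_N$. (If $l=N$, it consists of the empty conjunction.)

Each $C\in\mathcal C$ is consistent with $B_l$. Hence, for every $\zeta\in B_l$, the formula $C\wedge\zeta$ is consistent with $B_{l-1}$. As we are stuck, for every $\zeta\in B_l$ there is $C\in\mathcal C$ such that $C\wedge\neg\zeta$ is inconsistent with $B_{l-1}$. In other words, $B_l$ is the union of the sets
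\[
D_C=\{\zeta\in B_l\mid B_{l-1}\cup\{C\}\vdash\zeta\},\qquad C\in\mathcal C.
\]
One of these sets, say $D_C$, contains an upper bound of every small subset of $B_{l-1}$. Otherwise, the union of finitely many counterexamples would have no upper bound in $B_l$.

Let $\pi_i=B_{l-1}\cup\{C\}$. It is consistent and contains $P^i$, so (1) holds. A small set of consequences of $\pi_i$ follows from $C$ and a small $S\subseteq B_{l-1}$. Let $\zeta\in D_C$ be an upper bound of $S$. Then $C\wedge\zeta$ is as required in (2).
\end{proof}

Call $Y\subseteq A$ \emph{$\kappa$-locally definable} if on each small subset of $A$ it agrees with some $A$-definable set.

\begin{thm}\label{thm:split}
For every $p\in S_\varphi(A)$ there are a finite product $I$ of regular cardinals $<\kappa$ and $\kappa$-locally definable sets $\langle Y_i\mid i\in I\rangle$ such that for each $a\in A$ and all large enough $i$, we have $a\in Y_i$ iff $\varphi(x,a)\in p$.
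\end{thm}

\begin{proof}
First assume that $p$ is $k$-compressible. Take $\pi_i$ from Proposition \ref{prop:split} and let
\[
Y_i=\{a\in A\mid\pi_i\vdash\varphi(x,a)\}.
\]
Convergence follows from (1) and the consistency of $\pi_i$. Given a small $S\subseteq A$, apply (2) to the formulas $\varphi(x,a)$ with $a\in Y_i\cap S$, and let $\rho(x)$ be the resulting formula. Then $Y_i$ agrees on $S$ with the set defined by $\forall x(\rho(x)\to\varphi(x,y))$.

In general, do this for the types $q_1,\dots,q_m$ of Fact \ref{fact:BKS}, getting sets $Y^j_i$ for $i\in I_j$. Let $I=I_1\times\dots\times I_m$. Let $Y_{(i_1,\dots,i_m)}$ be the set of elements lying in more than half of the sets $Y^j_{i_j}$.
\end{proof}

For $\kappa=\aleph_1$, this says that every $\varphi$-type, over a set of any size, is the limit of an ordinary sequence of sets which are definable on every countable set.

\section{Boolean types}\label{sec:boolean}

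In this section $\B$ is a complete Boolean algebra. A \emph{partition} of $\fb\in\B$ is a set of pairwise disjoint nonzero elements with sum $\fb$.

We use forcing as follows. Let $p$ be a $\B$-type over a subset $A$ of a model $M$. A generic filter $G\subseteq\B$ gives an ordinary type $p_G=\{\psi\mid p(\psi)\in G\}$ over $A$, and $p(\psi)$ is the Boolean value of ``$\psi\in p_G$''. The structure $M$, its theory and its definable sets are the same in $V$ and in $V[G]$. So when $T$ is NIP, the results of Section \ref{sec:types} apply to $p_G$ inside $V[G]$.

\subsection{Limits of averages}

By \cite[Theorem 4.8]{KSS}, for a stable formula a Boolean type is an ordinary type on each piece of some partition of $1$. Here is the counterpart for dependent theories.

\begin{cor}\label{cor:averages}
Let $T$ be NIP, let $p$ be a $\B$-type over a set $A$ with $|A|\geq2$, and let $\varphi(x,y)$ be a formula. There is a partition of $1$ such that for each of its members $\fb$ there are a formula $\theta(y,z)$, a box $\Lambda$ and, for each $\alpha\in\Lambda$, pairwise disjoint elements $\langle\fb_{\alpha,d}\mid d\in A^z\rangle$ with sum $\fb$, satisfying the following. If we put
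\[
\fc_\alpha(a)=\sum\{\fb_{\alpha,d}\mid\C\models\theta(a,d)\},
\]
then for all $a\in A^y$,
\[
\fb\cdot p(\varphi(x,a))=\sum_{\alpha\in\Lambda}\fc_\alpha(a)=\sum_{\alpha\in\Lambda}\prod_{\beta\geq\alpha}\fc_\beta(a).
\]
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:intro-types} to $p_G$, and take a partition of $1$ deciding $\theta$ and the factors of the box. These factors are regular in $V[G]$, hence in $V$. Let $\fb_{\alpha,d}=\fb\cdot\|\dot d_\alpha=d\|$.
\end{proof}

\subsection{Generators and Suslin trees}

In this subsection $\kappa$ is regular and uncountable, and $\B$ is $\kappa$-c.c. We prove Theorem \ref{thm:intro-suslin}.

\begin{defn}
We say that $\B$ \emph{contains a $\kappa$-Suslin tree} if there are $\fb\neq0$ and partitions $\langle W_\xi\mid\xi<\kappa\rangle$ of $\fb$, each refining the earlier ones, with $W_\xi\cap W_{\xi+1}=\emptyset$ for all $\xi$.
\end{defn}

In this situation $\bigcup_\xi W_\xi$, ordered by $\geq$, is a tree of height $\kappa$. By the chain condition it has no antichain or chain of size $\kappa$, so it is a $\kappa$-Suslin tree in the usual sense.

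The next lemma is a standard forcing argument, which we include for completeness.

\begin{lem}\label{lem:approx}
Assume that $\B$ contains no $\kappa$-Suslin tree. Let $A\in V$, and let $Y\subseteq A$ be a set in $V[G]$ such that $Y\cap S\in V$ for every $S\in V$ of size $<\kappa$. Then $Y\in V$.
\end{lem}

\begin{proof}
We may assume that $A$ is an ordinal. Suppose that $\fb\neq0$ forces that $\dot Y$ is a counterexample, and decides the least $\delta$ with $\dot Y\cap\delta\notin V$. Then $\delta$ is a limit ordinal.

For $\gamma<\delta$, the set $\dot Y\cap\gamma$ has fewer than $\kappa$ possible values below $\fb$. Their Boolean values form a partition $U_\gamma$ of $\fb$, and these partitions get finer as $\gamma$ grows.

Suppose that $\cf(\delta)<\kappa$. Let $\Gamma\subseteq\delta$ be cofinal of size $<\kappa$. Choose $S\subseteq\delta$ of size $<\kappa$ which separates any two possible values of $\dot Y\cap\gamma$, for each $\gamma\in\Gamma$. From $Y\cap S\in V$ we can then compute $Y\cap\delta$ in $V$, a contradiction. So $\cf(\delta)\geq\kappa$.

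No nonzero element below $\fb$ decides $\dot Y\cap\delta$, so every member of $U_\gamma$ is split in some later partition. As $|U_\gamma|<\kappa\leq\cf(\delta)$, one later partition splits all the members of $U_\gamma$. Repeating this $\kappa$ times, and taking suprema at limit stages, we get a $\kappa$-Suslin tree in $\B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro-suslin}]
(1) implies (2). The complete subalgebra generated by the image of $p$ is again $\kappa$-c.c.\ and contains no $\kappa$-Suslin tree. So we may assume that it is $\B$. Let $A$ be the parameter set. If $|A|\leq1$ the image has size $<\kappa$, so assume $|A|\geq2$.

There are fewer than $\kappa$ formulas $\varphi(x,y)$. It is therefore enough to find, for each of them, fewer than $\kappa$ elements whose generated complete subalgebra contains all the values $p(\varphi(x,a))$.

The cardinal $\kappa$ remains regular in $V[G]$. Apply Theorem \ref{thm:split} there to the $\varphi$-part of $p_G$, and let $\dot I$ and $\dot Y_i$ be names for the resulting objects. Each $Y_i$ agrees with an $A$-definable set on every set $S\in V$ of size $<\kappa$. So $Y_i\cap S\in V$, and by Lemma \ref{lem:approx}, $Y_i\in V$.

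The order $\dot I$ is a finite product of cardinals $<\kappa$, so it also belongs to $V$. By the chain condition it has fewer than $\kappa$ possible values $I$. For each such $I$ and each $i\in I$, the set $\dot Y_i$ has fewer than $\kappa$ possible values $Y$. Hence fewer than $\kappa$ of the elements
\[
\fb_{I,i,Y}=\|\dot I=I\text{ and }\dot Y_i=Y\|
\]
are nonzero. Finally, by Theorem \ref{thm:split},
\[
p(\varphi(x,a))=\sum_I\ \sum_{i\in I}\ \prod_{j\geq i}\ \sum_{Y\ni a}\fb_{I,j,Y}.
\]

(2) implies (3) since $DLO$ is countable and NIP.

(3) implies (1). Suppose that $\langle W_\xi\mid\xi<\kappa\rangle$ is a $\kappa$-Suslin tree in $\B$. Let $\B_\xi$ be the complete subalgebra generated by $W_\xi$. These algebras are strictly increasing. By the chain condition, every sum in $\B$ is already the sum of fewer than $\kappa$ of its terms, so $\B^*=\bigcup_\xi\B_\xi$ is a complete subalgebra. Any subset of $\B^*$ of size $<\kappa$ lies in some $\B_\xi$, and so does not completely generate $\B^*$.

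Order the sets $W_\xi$ linearly, by recursion on $\xi$, so that for $\xi<\eta$ the map sending a member of $W_\eta$ to the member of $W_\xi$ above it is weakly increasing. Let $L$ be the set of all sums of initial segments of the sets $W_\xi$. Then $L$ is a chain in $\B$ which completely generates $\B^*$.

Choose an order embedding $\fc\mapsto a_\fc$ of $L$ into a model of $DLO$, with image $A$. Put
\[
p(x<a_\fc)=\fc,\qquad p(x=a_\fc)=0.
\]
Over a finite subset of $A$, the atoms of the algebra of formulas in $x$ are its points and the open intervals into which they divide the line. Our prescription sends the points to $0$ and the intervals to pairwise disjoint elements with sum $1$. So it extends to a $\B$-type over $A$. Its image completely generates $\B^*$, and (3) fails.
\end{proof}

\begin{cor}
Suslin's hypothesis is equivalent to the following statement. For every countable NIP theory and every complete c.c.c.\ algebra $\B$, the image of each $\B$-type in finitely many variables generates a countably generated complete subalgebra.
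\end{cor}

\begin{proof}
Apply Theorem \ref{thm:intro-suslin} with $\kappa=\aleph_1$. If there is no Suslin tree, every complete c.c.c.\ algebra satisfies (1). If there is one, then there is a normal one, and its regular open algebra is c.c.c.\ and fails (1).
\end{proof}

\begin{rem}
Dependence cannot be dropped from Theorem \ref{thm:intro-suslin}. If $T$ has IP then every complete algebra is the image of a Boolean type \cite[Remark 2.13]{KSS}. This includes the measure algebra of $2^{\omega_1}$, which is c.c.c., contains no Suslin tree and is not countably generated.
\end{rem}

\end{document}
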